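# Finite images of smooth varieties have quotient singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a normal complex variety which is the image of a smooth variety under a finite, or more generally an equidimensional, morphism has only quotient singularities. The underlying local theorem holds in every characteristic, provided the degree is invertible. We deduce both conjectures of Gurjar, Pradeep and Zhang, in all dimensions. In particular, the normal images of $\mathbf P^n$ are exactly the finite quotients of weighted projective spaces. We also deduce Popov's conjecture that every equidimensional representation of a connected reductive group is cofree, and we show that an equidimensional Fano fibration with smooth total space has smooth base.

## 1. Introduction

### The problem and earlier results

Let $Y\to X$ be a finite surjective morphism from a smooth complex variety to a normal one. Quotient singularities can occur on $X$. Can anything else occur?

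Gurjar, Pradeep and Zhang [GPZ, §6] made two conjectures of this kind.

1. If $X$ is a normal affine variety with a good $\mathbf C^*$-action, $\mathbf C^n\to X$ is a proper surjective equivariant morphism, and $\pi_1(X_{\rm reg})=1$, then $X\cong\mathbf C^n$.
2. A log del Pezzo surface $X$ with a surjective morphism $\mathbf P^2\to X$ is isomorphic to $\mathbf P(a,b,c)/G$, where $G\cong\pi_1(X_{\rm reg})$.

They classified the Gorenstein images of $\mathbf P^2$, apart from one undecided surface $V_8'$.

For surface germs the answer is classical: only quotient singularities occur (Brieskorn [Br], using Mumford's smoothness criterion). Miyanishi [Mi] and Gurjar–Shastri [GS] proved that a normal finite image of $\mathbf C^2$ is $\mathbf C^2/G$. Lazarsfeld [La] proved, using Mori theory, that a *smooth* positive-dimensional image of $\mathbf P^n$ is $\mathbf P^n$. Li and Zhou [LZ] recently extended Mori's theorem on ample tangent bundles to orbifolds.

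For germs of dimension at least three, as far as I know, only necessary conditions were available. For example, a normal finite image of a smooth germ is $\mathbf Q$-factorial, klt, and a rational homology manifold. The recent proof that bases of compact Lagrangian fibrations are projective spaces [O] starts from such germs, and uses global hyperkähler geometry to exclude those which are not quotients.

A related problem is **Popov's conjecture** [Po] from 1976, also called the Russian conjecture. It asserts that if a connected reductive group $G$ acts linearly on $V$ and $V\to V/\!/G$ is equidimensional, then $V$ is *cofree*: $k[V]$ is a free module over $k[V]^G$. The main known cases are simple groups [Po, Sc, Ad], irreducible representations of semisimple groups [Li], tori [W1], and groups with two simple factors [W2].

### Results

A finite extension of normal domains is called *Galois* if its extension of fraction fields is Galois, and *quasi-étale* if it is étale in codimension one.

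**Theorem A.** *Let $R$ be an excellent, normal, strictly henselian local domain. Let $R\subset S$ be a finite extension with $S$ a regular local ring, and suppose that $d=[\operatorname{Frac}S:\operatorname{Frac}R]$ is invertible in $R$. Let $A$ be the integral closure of $R$ in the largest subfield of $\operatorname{Frac}S$ which is Galois over $\operatorname{Frac}R$.*

*Then $A$ is regular. Thus $R=A^G$, where $A$ is a regular local ring and $G$ is a finite group of order dividing $d$.*

The condition on $d$ is automatic in residue characteristic zero.

**Theorem B.**

1. *Let $f:Y\to X$ be a holomorphic map from a complex manifold to a normal complex space. Let $x=f(y)$, and suppose that $\dim_y f^{-1}(x)=\dim_yY-\dim_xX$. Then $(X,x)\cong(\mathbf C^n/G_x,0)$ for a finite group $G_x\subset GL_n(\mathbf C)$ without pseudo-reflections.*
2. *Let $f:Y\to X$ be a projective, surjective, equidimensional morphism from a smooth complex variety to a normal variety, with general fibre $F$. Then $|G_x|$ divides $\chi(F,\mathcal O_F)$ for every $x\in X$. In particular, if $F$ is Fano or rationally connected, then $X$ is smooth and $f$ is flat.*

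Conversely, a quasi-projective variety with quotient singularities has a finite cover by a smooth variety [KV]. So the existence of such a cover characterizes quotient singularities among normal quasi-projective varieties. Part (1) also applies to the base of any equidimensional Lagrangian fibration, compact or not. Part (2) extends Ando's smoothness theorem for bases of conic bundle contractions [An] to fibres of any dimension.

In the next two theorems, $k$ is algebraically closed of characteristic zero.

**Theorem C.**

1. *Let $S=k[x_1,\dots,x_n]$ be graded by positive weights, and let $R\subset S$ be a normal graded subalgebra over which $S$ is finite. There are a graded polynomial algebra $A$ with $R\subset A\subset S$ and a finite group $G$ of graded automorphisms of $A$ such that $R=A^G$ and $R\subset A$ is quasi-étale. If $k=\mathbf C$, then $G\cong\pi_1((\operatorname{Spec}R)_{\rm reg})$.*
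2. *A normal complex projective variety $X$ of positive dimension admits a surjective morphism from $\mathbf P^n$ if and only if $X\cong\mathbf P(a_0,\dots,a_n)/G$ for some weights $a_i$ and some finite group $G$. One can take $G\cong\pi_1(X_{\rm reg})$, acting freely in codimension one.*

This proves both conjectures of [GPZ].

**Theorem D.** *Let $V$ be a finite-dimensional $k$-vector space. Let $R\subset k[V]$ be a finitely generated graded subalgebra which is integrally closed in $k[V]$. Suppose that the common zero set of $R_+$ in $V$ has codimension $\dim R$. Then $R$ is a polynomial algebra and $k[V]$ is a free $R$-module.*

*In particular, Popov's conjecture holds for every connected reductive group.*

### Method

We prove a version of Chevalley's theorem on reflection groups for singular rings (Theorem 3.1): a group generated by subgroups with regular invariant rings has a regular invariant ring. Theorem A follows by applying this to the conjugates of $S$ in a Galois closure.

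The idea is simplest in characteristic $p$. By Hochster and Huneke, the absolute integral closure $R^+$ is flat over every regular finite extension of $R$. Consider the module of relations over $R^+$ among generators of $\mathfrak m_R$, and reduce it modulo the maximal ideal of $R^+$. The result is a finite-dimensional Galois representation. By flatness, the subgroup fixing any regular finite extension acts trivially on it. An averaging argument modelled on Chevalley's [Ch] then finishes the proof.

In characteristic zero we replace $R^+$ by an ultraproduct, following Aschenbrenner and Schoutens [AS].

## 2. A big Cohen–Macaulay algebra with Galois symmetry

For a domain $T$, let $T^+$ be its integral closure in an algebraic closure of its fraction field. If $T$ is henselian local, then $T^+$ is local. A regular sequence $\mathbf x$ on a module $M$ is required to satisfy $M\ne\mathbf xM$.

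We use the following known results.

**(F1)** If $T$ is a complete Noetherian local domain of characteristic $p>0$, every system of parameters of $T$ is a regular sequence on $T^+$ [HH, Theorem 5.15].

**(F2)** If $T$ is a complete normal Noetherian local domain of mixed characteristic $(0,p)$, every system of parameters beginning with $p$ is a regular sequence on $T^+$ [Bh, Theorem 1.1 and Corollary 5.17]. This is needed only in mixed characteristic, and not for Theorems B–D.

**(F3)** Let $(T,\mathfrak m)$ be a Noetherian local ring and $M$ any $T$-module. If one system of parameters is a regular sequence on $M$, then every system of parameters is a regular sequence on the $\mathfrak m$-adic completion of $M$ [BH, Corollary 8.5.3].

**(F4)** A module over a regular local ring is flat if every system of parameters is a regular sequence on it [HH, 6.7].

**(F5)** Let $k$ be a field and $t=(t_1,\dots,t_n)$. A finite system of polynomial equations over $k[t]$ with a solution in $k[[t]]$ has a solution in the henselization of $k[t]$ at the origin [Ar, Theorem 1.10].

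**Proposition 2.1.** *Let $R$ be a complete normal Noetherian local domain with separably closed residue field. Let $R\subset T$ be a finite Galois extension with group $G$. There are a $T$-algebra $B$ and a proper ideal $\mathfrak b\subset B$ containing $\mathfrak m_TB$ such that:*

*(a) every system of parameters of $T$ is a regular sequence on $B$;*

*(b) every $g\in G$ lifts to a ring automorphism $\tilde g$ of $B$ with $\tilde g(b)-b\in\mathfrak b$ for all $b\in B$.*

Here "lifts" means that $\tilde g$ and $g$ are compatible with the map $T\to B$. The lifts need not form a group action. Note that (b) implies $\tilde g(\mathfrak b)\subset\mathfrak b$.

The case of characteristic zero needs two lemmas. Let $k$ be algebraically closed of characteristic zero, and put $P=k[[t_1,\dots,t_n]]$. We write $\prod_{\mathcal U}$ for an ultraproduct, and "almost all" refers to the ultrafilter $\mathcal U$. The first lemma is a weak form of a result of [AS]; we include its proof.

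**Lemma 2.2.** *There are algebraically closed fields $k_\lambda$ of positive characteristic, an ultrafilter $\mathcal U$ on their index set, and a ring homomorphism*
$$\eta:P\longrightarrow P_\infty:=\prod_{\mathcal U}P_\lambda,\qquad P_\lambda:=k_\lambda[[t_1,\dots,t_n]],$$
*such that $\eta(t_i)=t_i$ and $\eta(k)\subset L:=\prod_{\mathcal U}k_\lambda$.*

*Proof.* Let $\{C_\lambda\}$ be the directed set of finitely generated $\mathbf Z$-subalgebras of $P$ containing $t_1,\dots,t_n$. Fix $\lambda$. The subalgebra $k[C_\lambda]\subset P$ is finitely presented over $k[t]$. By (F5), there is a $k[t]$-algebra homomorphism $\phi:k[C_\lambda]\to k[[t]]$ whose image lies in the henselization of $k[t]$.

Any finitely many elements of this henselization have all their Taylor coefficients in a finitely generated subring $D\subset k$. Indeed, they come from an étale $k[t]$-algebra with a $k$-point over the origin. The algebra, the point and the elements descend to an étale $D[t]$-algebra with a $D$-point over $t=0$, for some such $D$. By étaleness, that point extends uniquely to a $D[[t]]$-point, which gives the Taylor expansions.

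We may therefore choose $D$ with $\phi(C_\lambda)\subset D[[t]]$. A maximal ideal of $D$ has finite residue field; let $k_\lambda$ be its algebraic closure. Reducing coefficients gives a homomorphism $\eta_\lambda:C_\lambda\to P_\lambda$. It fixes the $t_i$ and sends $C_\lambda\cap k$ into $k_\lambda$.

Choose $\mathcal U$ containing the set $\{\lambda:C_\lambda\supset C_\mu\}$ for every $\mu$. For $a\in P$, the element $\eta_\lambda(a)$ is defined for almost all $\lambda$. Put $\eta(a)=(\eta_\lambda(a))_\lambda$. ∎

**Lemma 2.3.** *The map $\eta$ is injective. Let $f\in P[z]$ be monic and irreducible, and write $\eta(f)=(f_\lambda)_\lambda$ with $f_\lambda\in P_\lambda[z]$ monic of the same degree. Then $f_\lambda$ is irreducible over $\operatorname{Frac}P_\lambda$ for almost all $\lambda$.*

*Proof.* The field $L$ is algebraically closed. Regard $k$ as a subfield of $L$ through $\eta$. Taking ultraproducts coefficient by coefficient defines a ring homomorphism
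$$\rho:P_\infty\to L[[t]],\qquad \Big(\sum_\alpha c_{\lambda,\alpha}t^\alpha\Big)_\lambda\longmapsto\sum_\alpha(c_{\lambda,\alpha})_\lambda\,t^\alpha .$$
The composite $\rho\eta$ is the identity on $k[t]$ and maps $(t)^m$ into $(t)^m$ for every $m$. It is therefore the natural inclusion $k[[t]]\subset L[[t]]$. In particular $\eta$ is injective.

Suppose that almost all $f_\lambda$ are reducible. Since $P_\lambda$ is normal, each of them is a product of two monic polynomials of positive degree over $P_\lambda$. These degrees are constant for almost all $\lambda$. Applying $\rho$, we get a nontrivial monic factorization $f=f'f''$ over $L[[t]]$.

The group $\operatorname{Aut}(L/k)$ acts coefficientwise on $L[[t]]$ and permutes the finitely many monic factors of $f$. Hence each Taylor coefficient occurring in $f'$ or $f''$ has a finite orbit. An element of $L\setminus k$ is transcendental over $k$ and has an infinite orbit. So $f',f''\in P[z]$, a contradiction. ∎

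*Proof of Proposition 2.1.* It suffices to construct a $T$-algebra $B_0$ and a proper ideal $\mathfrak b_0\supset\mathfrak m_TB_0$ which satisfy (b), and satisfy (a) for one system of parameters. Indeed, let $B$ then be the $\mathfrak m_T$-adic completion of $B_0$, and let $\mathfrak b$ be the kernel of
$$B\to B_0/\mathfrak m_TB_0\to B_0/\mathfrak b_0.$$
Each $\tilde g$ preserves $\mathfrak m_TB_0$, so it extends to $B$ and still satisfies (b). Property (a) follows from (F3).

*Positive residue characteristic.* Take $B_0=T^+$, with its maximal ideal $\mathfrak b_0$. Every $g\in G$ extends to an $R$-automorphism of $T^+$. The field $T^+/\mathfrak b_0$ is algebraic, hence purely inseparable, over the residue field of $R$. So the extension of $g$ acts trivially on it. The regular sequence is supplied by (F1) or (F2).

*Residue characteristic zero.* By Cohen's structure theorem, $R$ is finite over a subring $P=k[[t_1,\dots,t_n]]$ with $k$ algebraically closed. Embed $T$ in a finite Galois extension $T'$ of $P$. Every element of $G$ extends to an element of $\operatorname{Gal}(T'/P)$. With the notation of Lemma 2.2, put
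$$B_0=\prod_{\mathcal U}P_\lambda^+,\qquad \mathfrak b_0=\prod_{\mathcal U}\mathfrak m_{P_\lambda^+}.$$
The ring $B_0$ is a normal local domain with maximal ideal $\mathfrak b_0$, since these properties pass to ultraproducts. It contains $P$ through $\eta$. By (F1), $t_1,\dots,t_n$ is a regular sequence on each $P_\lambda^+$, and hence on $B_0$.

Choose $\theta\in T'$ generating $\operatorname{Frac}T'$ over $\operatorname{Frac}P$, and let $f\in P[z]$ be its minimal polynomial. Each $f_\lambda$ has a root in $P_\lambda^+$, so $f$ has a root in $B_0$. This gives an embedding $\operatorname{Frac}T'\subset\operatorname{Frac}B_0$ over $P$, and $T'\subset B_0$ by normality. The prime ideal $\mathfrak b_0\cap T$ contains the $t_i$, so it equals $\mathfrak m_T$.

Let $g\in\operatorname{Gal}(T'/P)$. Write $\theta=(\theta_\lambda)$ and $g\theta=(\theta'_\lambda)$. For almost all $\lambda$, both $\theta_\lambda$ and $\theta'_\lambda$ are roots of $f_\lambda$, and $f_\lambda$ is irreducible by Lemma 2.3. For these $\lambda$, choose $g_\lambda\in\operatorname{Aut}(P_\lambda^+/P_\lambda)$ with $g_\lambda\theta_\lambda=\theta'_\lambda$.

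The automorphism $\tilde g=(g_\lambda)$ of $B_0$ fixes $P$ and sends $\theta$ to $g\theta$, so it extends $g$. Each $g_\lambda$ acts trivially on the residue field $k_\lambda$ of $P_\lambda^+$. Hence $\tilde g$ acts trivially on $B_0/\mathfrak b_0$. ∎

## 3. The local theorem

**Theorem 3.1.** *Let $R$ be an excellent, normal, strictly henselian local domain, and let $R\subset T$ be a finite Galois extension with group $G$. Suppose that $G$ is generated by subgroups $H_1,\dots,H_r$ such that every $T^{H_i}$ is regular. Suppose also that $[G:H_1]$ is invertible in $R$. Then $R$ is regular.*

*Proof.* Since $R$ is henselian, $T$ is local. By excellence, $\widehat R$ and $\widehat T=T\otimes_R\widehat R$ are normal domains. Taking invariants commutes with this flat base change, and regularity can be tested after completion. So we may assume that $R$ is complete. Let $(B,\mathfrak b)$ be as in Proposition 2.1.

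Choose generators $y_1,\dots,y_m$ of $\mathfrak m_R$. For an $R$-algebra $C$, put
$$Z(C)=\Big\{(c_1,\dots,c_m)\in C^m:\ \sum_j c_jy_j=0\Big\}.$$
The group $G$ acts coordinatewise on $Z(T)$, and each lift $\tilde g$ acts compatibly on $Z(B)$. Define the $T$-submodule
$$N=\ker\big(Z(T)\to Z(B)/\mathfrak bZ(B)\big).$$
It is $G$-stable, because each $\tilde g$ maps $\mathfrak bZ(B)$ into itself.

Let $H$ be one of the $H_i$, and put $S=T^H$. A system of parameters of $S$ is also one of $T$. By (F4), $B$ is flat over $S$, and therefore
$$Z(B)=Z(S)\otimes_SB.\tag{1}$$

*Step 1: $H$ acts trivially on $Z(T)/N$.* Let $z\in Z(T)$ and $h\in H$. By (1), the image of $z$ in $Z(B)$ is $\sum_\nu b_\nu s_\nu$ for some $b_\nu\in B$ and $s_\nu\in Z(S)$. Since $h$ fixes the $s_\nu$, the image of $hz-z$ is
$$\sum_\nu\big(\tilde h(b_\nu)-b_\nu\big)s_\nu\in\mathfrak bZ(B).$$
Thus $hz-z\in N$.

*Step 2: $N\cap Z(S)=\mathfrak m_SZ(S)$.* By (1),
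$$Z(B)/\mathfrak bZ(B)=\big(Z(S)/\mathfrak m_SZ(S)\big)\otimes_{S/\mathfrak m_S}B/\mathfrak b.$$
The ring $B/\mathfrak b$ is a nonzero algebra over the field $S/\mathfrak m_S$. So $Z(S)/\mathfrak m_SZ(S)$ injects into the right side, which proves the claim.

*Step 3: averaging.* The $H_i$ generate $G$. By Step 1, all of $G$ acts trivially on $Z(T)/N$.

Now take $S=T^{H_1}$ and $d=[G:H_1]$. For $z\in Z(S)$, put
$$z^\natural=\frac1d\sum_{gH_1\in G/H_1}gz.$$
This vector is $G$-invariant, so $z^\natural\in Z(R)$. Each $gz$ is congruent to $z$ modulo $N$. Hence, by Step 2,
$$z-z^\natural\in N\cap Z(S)=\mathfrak m_SZ(S).$$
The $S$-module $Z(S)$ is finitely generated, so Nakayama's lemma gives $Z(S)=S\cdot Z(R)$.

Computing Tor from a free resolution of $R/\mathfrak m_R$ which begins with $R^m\to R$, we obtain
$$\operatorname{Tor}_1^R(R/\mathfrak m_R,S)=Z(S)\big/\big(S\cdot Z(R)\big)=0.$$
So the finite $R$-module $S$ is free. Regularity descends along flat local homomorphisms [Ma, Theorem 23.7]. Hence $R$ is regular. ∎

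*Proof of Theorem A.* The extension of fraction fields is separable, since $d$ is invertible. Let $T$ be the integral closure of $R$ in a Galois closure, and let $\Gamma$ be the Galois group. Since $S$ is normal, $S=T^H$ for a subgroup $H$ of index $d$.

Let $\Gamma_0$ be the subgroup generated by all conjugates of $H$. It is the smallest normal subgroup containing $H$, so $A=T^{\Gamma_0}$. The ring $A$ is normal, and it is excellent and strictly henselian because it is finite over $R$.

Each ring $T^{\gamma H\gamma^{-1}}=\gamma(S)$ is regular, and $[\Gamma_0:H]$ divides $d$. Theorem 3.1, applied to $A\subset T$, shows that $A$ is regular. Finally $R=A^G$ with $G=\Gamma/\Gamma_0$, whose order divides $d$. ∎

**Remark.** The hypothesis on $d$ cannot be dropped from Theorem A. In characteristic $p$, let $R$ be the $p$-th Veronese subring of $S=\overline{\mathbf F}_p[[x,y]]$. The extension is purely inseparable, so $A=R$, which is singular.

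In the applications we use two standard facts in characteristic zero. First, a finite group acting on a smooth germ, or by graded automorphisms on a positively graded polynomial algebra, acts linearly in suitable coordinates, which can be taken homogeneous in the graded case.

Second, let $G\subset GL(V)$ be finite, and let $G_0$ be the normal subgroup generated by its pseudo-reflections. Then $V/G_0$ is an affine space [Ch]. The map $V/G_0\to V/G$ is quasi-étale, because $G_0$ contains the inertia group of every prime divisor of $V$. We call the passage from $(V,G)$ to $(V/G_0,G/G_0)$ *removing the pseudo-reflections*.

## 4. Equidimensional maps

*Proof of Theorem B(1).* Put $n=\dim_xX$. In local coordinates at $y$, a general $n$-dimensional linear subspace $Y'$ through $y$ meets $f^{-1}(x)$ in an isolated point at $y$. So
$$R=\mathcal O_{X,x}\longrightarrow S=\mathcal O_{Y',y}$$
is finite. It is injective, because $R$ is a domain of the same dimension as $S$.

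Analytic local rings are excellent and strictly henselian. Theorem A gives $R=A^G$ with $A$ regular. The ring $A$ is finite over $R$, so it is an analytic local ring, and hence a ring of convergent power series. Linearize the action and remove the pseudo-reflections. ∎

*Proof of Theorem B(2).* By (1), the point $x$ has an analytic neighbourhood $U/G$, where $G=G_x$ and $U\subset\mathbf C^n$ is a $G$-stable ball. Let $q:U\to U/G$ be the quotient map, and replace $Y$ by $f^{-1}(U/G)$.

The branch locus $\Sigma$ of $q$ has codimension at least two. By equidimensionality, so does $f^{-1}(\Sigma)$. Since $Y$ is a manifold, the $G$-covering of $Y\setminus f^{-1}(\Sigma)$ pulled back from $q$ extends to an unramified $G$-covering $p:\widetilde Y\to Y$.

By Riemann's extension theorem, the projection to $U$ extends to an equivariant holomorphic map $\tilde f:\widetilde Y\to U$ with $q\tilde f=fp$. This map is proper. It is an equidimensional map between manifolds, so it is flat. Its general fibre is isomorphic to a general fibre of $f$. Hence the scheme-theoretic fibre $F_0=\tilde f^{-1}(0)$ satisfies
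$$\chi(F_0,\mathcal O_{F_0})=\chi(F,\mathcal O_F).$$

The space $F_0$ is finite over $f^{-1}(x)$, so it is a projective scheme, and $G$ acts freely on it. The Euler characteristic of the structure sheaf is multiplicative in finite étale covers [Fu, Example 18.3.9]. Therefore $|G|$ divides $\chi(F,\mathcal O_F)$.

If $F$ is Fano or rationally connected, then $\chi(F,\mathcal O_F)=1$. So every $G_x$ is trivial and $X$ is smooth. Then $f$ is an equidimensional map between smooth varieties, hence flat. ∎

## 5. The conjectures of Gurjar, Pradeep and Zhang

*Proof of Theorem C(1).* The algebra $R$ is finitely generated, by the Artin–Tate lemma. The completions at the irrelevant ideals are $\widehat R=\prod_jR_j$ and $\widehat S=\prod_jS_j$, and they satisfy the hypotheses of Theorem A. Let $A'\subset\widehat S$ be the regular ring given by that theorem, and put $G=\operatorname{Aut}(A'/\widehat R)$.

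The grading defines an action of $k^*$ on $\widehat S$ which preserves $\widehat R$. It preserves $A'$, since $A'$ is the largest Galois subextension. The image of $A'$ in each finite-dimensional quotient $\widehat S/\prod_{j>m}S_j$ is therefore a graded subspace. Also, $A'$ is closed in $\widehat S$, being a submodule of a finite $\widehat R$-module. It follows that
$$A'=\prod_jA_j,\qquad A_j=A'\cap S_j.$$
The graded algebra $A=\bigoplus_jA_j$ is finite over $R$ and has regular completion $A'$. So $A_+/A_+^2$ has dimension $n$, and $A$ is a polynomial algebra on homogeneous generators.

Conjugation gives a homomorphism $k^*\to\operatorname{Aut}(G)$. It is trivial, because the divisible group $k^*$ has no nontrivial finite quotient. Hence $G$ preserves each $A_j$, and $A^G=R$. After removing the pseudo-reflections, $R\subset A$ is quasi-étale.

Let $k=\mathbf C$. By purity of the branch locus, $\operatorname{Spec}A\to\operatorname{Spec}R$ is étale over the smooth locus. The preimage of that locus is the complement in $\mathbf C^n$ of a closed set of codimension at least two, so it is simply connected. Thus $G\cong\pi_1((\operatorname{Spec}R)_{\rm reg})$. ∎

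In the first conjecture of [GPZ], the good action gives $R=\mathbf C[X]$ a positive grading. The ring $S=\mathbf C[\mathbf C^n]$ is a graded domain finite over $R$, so it is also positively graded, with $S_0=\mathbf C$. Being regular, it is a polynomial algebra on homogeneous generators. The conjecture is therefore the case $G=1$ of Theorem C(1).

*Proof of Theorem C(2).* Every $\mathbf P(a_0,\dots,a_n)$ is a finite quotient of $\mathbf P^n$. This proves the "if" direction.

Conversely, let $f:\mathbf P^n\to X$ be surjective. Choose a very ample line bundle $H$ on $X$. Then $f^*H\cong\mathcal O(e)$ with $e>0$. Pullback embeds the normal ring
$$R=\bigoplus_{m\ge0}H^0(X,H^{\otimes m})$$
in $S=\mathbf C[x_0,\dots,x_n]$, with the $m$-th summand in degree $me$. The pulled-back sections of $H$ have no common zero on $\mathbf P^n$, so $S$ is finite over $R$.

By part (1), $R=A^\Gamma$, where $A$ is a graded polynomial algebra which is quasi-étale over $R$. Put $W=\operatorname{Proj}A=\mathbf P(a_0,\dots,a_n)$, and let $G$ be the image of $\Gamma$ in $\operatorname{Aut}(W)$. Then $X=\operatorname{Proj}R=W/G$.

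We claim that $q:W\to X$ is quasi-étale. The Veronese ring $A^{(e)}=\bigoplus_mA_{me}$ is normal and lies between $R$ and $A$, so it is quasi-étale over $R$. Let $0\ne s\in H^0(X,H)$, and write $R_{(s)}$ and $A_{(s)}$ for the degree zero parts of the localizations at $s$. Inverting $s$ turns $R\subset A^{(e)}$ into
$$R_{(s)}[s,s^{-1}]\subset A_{(s)}[s,s^{-1}].$$
Hence $R_{(s)}\subset A_{(s)}$ is quasi-étale. These charts cover $X$, which proves the claim.

It remains to identify $G$. We may present $W$ with well-formed weights, meaning that any $n$ of them have greatest common divisor $1$. Let $\Omega\subset\mathbf C^{n+1}$ be the set of points with at most one zero coordinate. It is simply connected, and $\mathbf C^*$ acts freely on it. So $\Omega/\mathbf C^*$ is a smooth, simply connected open subset of $W$ whose complement has codimension at least two.

It follows that every smooth Zariski open subset of $W$ with complement of codimension at least two is simply connected. By purity, $q$ is étale over $X_{\rm reg}$, and $q^{-1}(X_{\rm reg})$ is such a subset. Therefore $G\cong\pi_1(X_{\rm reg})$. ∎

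This also settles the exceptional case in the main theorem of [GPZ].

**Corollary 5.1.** *There is no nonconstant morphism $\mathbf P^2\to V_8'$. Every normal Gorenstein surface which is an image of $\mathbf P^2$ is isomorphic to $\mathbf P^2/G$ for a finite group $G$.*

*Proof.* The surface $V_8'$ has simply connected smooth locus and a singular point of type $E_8$ [GPZ, §3]. A nonconstant morphism $\mathbf P^2\to V_8'$ would be finite and surjective. By Theorem C(2), $V_8'$ would then be a weighted projective plane. Such a plane has only cyclic quotient singularities, a contradiction. The second assertion now follows from [GPZ, Theorem 1(3)]. ∎

## 6. Popov's conjecture

*Proof of Theorem D.* Put $N=\dim V$ and $n=\dim R$, and let $\pi:V\to X=\operatorname{Spec}R$ be the natural map. The ring $R$ is normal, because it is integrally closed in the normal domain $k[V]$.

The zero set of $R_+$ is a cone of dimension $N-n$. Choose independent linear forms $\ell_1,\dots,\ell_{N-n}$ whose common kernel $E$ meets this cone only at the origin. By the graded Nakayama lemma, $k[V]$ is finite over $R[\ell_1,\dots,\ell_{N-n}]$. This has two consequences:

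- every fibre of $\pi$ has dimension at most $N-n$;
- the restriction map $R\to k[E]$ is finite, and it is injective because $R$ is a domain of dimension $n=\dim E$.

By Theorem C(1), there is a finite quasi-étale extension $R\subset A$ with $A$ a graded polynomial algebra. We show that $A=R$.

Let $X^\circ\subset X$ be the open set over which $\operatorname{Spec}A\to X$ is étale. Its complement has codimension at least two. By the bound on fibre dimensions, the complement of $V^\circ=\pi^{-1}(X^\circ)$ in $V$ also has codimension at least two. By purity, and since affine space is simply connected in characteristic zero, every finite étale cover of $V^\circ$ is trivial.

Hence $V^\circ\to X$ lifts to $\operatorname{Spec}A$. The lift gives a homomorphism of $R$-algebras
$$A\longrightarrow\Gamma(V^\circ,\mathcal O)=k[V].$$
Its kernel meets $R$ in zero, and $A$ is a domain integral over $R$, so it is injective. Its image is integral over $R$, and therefore equals $R$. Thus $R=A$ is a polynomial algebra.

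The $n$ homogeneous generators of $R$, together with the $\ell_i$, form a homogeneous system of parameters of the Cohen–Macaulay ring $k[V]$. So $k[V]$ is free over the polynomial ring $R[\ell_1,\dots,\ell_{N-n}]$, and hence over $R$.

Finally, let a connected reductive group $G$ act linearly on $V$, with $V\to V/\!/G$ equidimensional. The algebra $R=k[V]^G$ is finitely generated and graded, and the zero set of $R_+$ has codimension $\dim R$. An element of $k[V]$ which is integral over $R$ has a finite $G$-orbit, so it is invariant because $G$ is connected. Thus $R$ is integrally closed in $k[V]$, and the first part of the theorem applies. ∎

Reductivity was used only for finite generation. The same conclusion therefore holds for every connected linear algebraic group whose ring of invariants is finitely generated and whose quotient map is equidimensional.
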